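\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\e}{{\mathrm e}}
\newcommand{\E}{{\mathbf e}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\q}{{\mathfrak q}}
\newcommand{\s}{{\mathfrak s}}
\renewcommand{\a}{{\mathfrak a}}
\renewcommand{\b}{{\mathfrak b}}
\renewcommand{\c}{{\mathfrak c}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\osc}{\operatorname{osc}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newenvironment{inputlist}
  {\begin{enumerate}\renewcommand{\labelenumi}{\textup{(I$_{\arabic{enumi}}$)}}}
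  {\end{enumerate}}
\newenvironment{outputlist}
  {\begin{enumerate}\renewcommand{\labelenumi}{\textup{(O$_{\arabic{enumi}}$)}}}
  {\end{enumerate}}

\title[Theta sums and partition functions over polytopes]{Computation of theta sums and partition functions over rational polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the sum of a weight $h(x)\,\e^{f(x)}\,\e^{2\pi i\phi(x)}$ over the lattice points of a rational polytope, where $h$, $f$ and $\phi$ are rational polynomials. In fixed dimension, Barvinok's generating functions evaluate such sums when $f$ and $\phi$ are linear, and an algorithm of Hiary handles a quadratic $\phi$ on an interval. We prove that in every fixed dimension the sum can be computed to any given number of bits in polynomial time whenever $\deg f\le 3$ and $\deg\phi\le 2$. Raising either bound by one makes the problem $\#$P-hard already in the plane. The algorithm does not use unimodular cones. It replaces the polytope by a short combination of Gaussians and evaluates the resulting theta series by symplectic reduction. As applications, we count the integer points of a fixed quadric in the $n$-th dilate of a polytope in time $n^{2+o(1)}$, in any fixed dimension, and we evaluate the zeta function of a fixed number field of degree $d$ at $\frac12+it$ in time $t^{d/3+o(1)}$.
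\end{abstract}

\maketitle

{\scriptsize\tableofcontents}

\section{Introduction}

Many quantities in number theory, statistics and optimization are sums over the lattice points of a convex polytope. For a rational polytope $\p\subset\R^d$ and a \emph{weight function} $W$, put
$$
S(\p,W)=\sum_{x\in\p\cap\Z^d}W(x).
$$
The number of terms can be exponential in the size of the input. A basic question is therefore which weights allow $S(\p,W)$ to be evaluated in polynomial time. We consider the weights
\begin{equation}\label{weight}
W(x)=h(x)\,\e^{f(x)}\,\E(\phi(x)),\qquad \E(t):=\e^{2\pi i t},
\end{equation}
where the \emph{amplitude} $h$, the \emph{exponent} $f$ and the \emph{phase} $\phi$ are polynomials with rational coefficients. For $\phi=0$ and $h=1$ the sum is a partition function. For $f=0$ it is a Weyl sum, which is called a \emph{theta sum} when $\phi$ is quadratic. The aim of this article is to determine, in every fixed dimension $d\ge2$, the degrees of $f$ and $\phi$ for which the problem is tractable.\smallbreak

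Let us recall what is known. Barvinok \cite{Bar94} showed that the lattice points of $\p$ can be counted in polynomial time when $d$ is fixed. His method writes the sum of $\e^{\la\xi,x\ra}$ as a short rational function \cite{BP}, and differentiation then gives polynomial amplitudes \cite{DHKW}. Another algorithm for this generating function was given recently by Xin and Zhang \cite{XZ}. In varying dimension the counting problem is hard. There Barvinok \cite{Bar06} computed the highest Ehrhart coefficients of a simplex, and Baldoni, Berline, De Loera, K\"oppe and Vergne \cite{BBDKV} extended this to simple polytopes and to weights such as powers of linear forms. These methods end with a geometric series, so they require $f$ and $\phi$ to be linear.

A different line of work concerns quadratic phases. Hiary \cite{Hia1} proved that a theta sum over an \emph{interval}, with a polynomial amplitude, can be computed in polynomial time; see also \cite{Kuz}. He used this to evaluate $\zeta(\frac12+it)$ in time $t^{1/3+o(1)}$, and by further ideas in time $t^{4/13+o(1)}$ \cite{Hia2}. In several variables there are algorithms for sums \emph{without boundary}, namely complete quadratic sums modulo an integer \cite{CCLL} and Riemann theta series \cite{DHBHS,EK}. To our knowledge, no polynomial-time algorithm was known for a general quadratic phase on a polygon, or even on a rectangle.\smallbreak

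Our main result (Theorem~\ref{main}) contains the theorems of Barvinok and Hiary as special cases. Let $M$ be the maximum of $f$ on $\p\cap\Z^d$. The theorem says that if $d$ is fixed and
$$
\deg f\le 3,\qquad \deg\phi\le 2,
$$
then $\e^{-M}S(\p,W)$ can be computed with error at most $2^{-\nu}$ in time polynomial in $\nu$ and in the size of the input. No convexity of $f$ and no Diophantine condition on $\phi$ is assumed. Both degree bounds are best possible: with a cubic phase, or with a quartic exponent, the problem is $\#$P-hard for rectangles in the plane (Theorem~\ref{hard}).

The key point is to remove the boundary of the polytope rather than to decompose it. We approximate $h$ times the indicator function of $\p$, in the $\ell^1$-norm on $\Z^d$, by polynomially many Gaussians. Multiplying a Gaussian by a quadratic phase gives a Gaussian again, and its sum over all of $\Z^d$ is a Riemann theta series. A separate geometric argument reduces the factor $\e^f$ to a polynomial amplitude.\smallbreak

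The paper is organized as follows. Section~\ref{s:prelim} collects preliminaries, and Section~\ref{s:ideas} sketches the method. In Section~\ref{s:gauss} we prove the approximation by Gaussians. In Section~\ref{s:theta} we evaluate theta series in polynomial time and settle the case $f=0$. In Section~\ref{s:local} we enclose the points where $f$ is nearly maximal in a few polytopes on which $f$ is nearly constant. Section~\ref{s:main} contains the main theorem and its applications, and Section~\ref{s:hard} the hardness results.

We add three comments on sources and scope. First, several ingredients are borrowed. Marklof and Welsh \cite{MW} \emph{estimate} theta sums over boxes by splitting the cut-off into smooth pieces at geometrically spaced scales and applying the symplectic group to each piece. Our algorithm follows the same plan. The approximation of $1/|t|$ by Gaussians is a standard tool of numerical analysis \cite{BM}. The reduction of theta series goes back to Siegel; we include a proof because we need a polynomial bound for unreduced input. The hardness proof adapts the reduction of Manders and Adleman \cite{MA}.

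Second, the normalization requires the number $M$, whose computation is an integer optimization problem. See \cite{DPW,DPHWZ} for the plane and \cite{Her} for a recent discussion of the quadratic case. Section~\ref{s:local} combines the cells of \cite{HL,CHKM} with Lenstra's branching \cite{Len} and with gradient cuts at central lattice points as in \cite{OWW}. We believe that a related combination appears in recent work of Ari and Hildebrand on integer quadratic programming. We prove everything that we use, and we claim no priority for the computation of $M$. Our subject is the sum.

Third, the exponent of the running time grows with $d$. We have not optimized it or implemented the algorithm. The case $d=1$ with a phase of fixed degree at least three is not decided here.

\section{Preliminaries}\label{s:prelim}

\subsection{Polytopes, polynomials and precision}

The dimension $d$ is fixed throughout, and constants may depend on it. A \emph{polytope} is a bounded set given by finitely many linear inequalities with integer coefficients, in binary encoding. Its vertices, a triangulation, and the lattice points of its affine hull (as an affine lattice) can be computed in polynomial time \cite{Sch}. We write $[\s]$ for the indicator function of a set $\s$, and $|x|$ for the Euclidean norm. Polynomials are given in dense representation with coefficients in binary, so that the degree is at most the size of the input.

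The precision $\nu$ is given in unary. The number $\pi$, logarithms, square roots, and the values $\E(t)$ and $\e^{-|t|}$ at rational $t$ can be computed within $2^{-\nu}$ in polynomial time \cite{Bre}. We call a number \emph{moderate} if its absolute value is at most $2^P$, where $P$ is an explicit polynomial in the size of the input. To evaluate a sum of products of polynomially many moderate numbers within $2^{-\nu}$, polynomially many bits of each number suffice.

\begin{lemma}\label{moments}
For $T\ge1$ and an integer $D\ge0$,
$$
\sum_{x\in\Z^d}(1+|x|)^D\,\e^{-\pi|x|^2/T^2}\le (D+1)^D\,3^d\,T^{D+d}.
$$
\end{lemma}

\begin{proof}
For $u\ge0$ we have $(1+u)^D\e^{-\pi u^2/2}\le(D+1)^D$, as one sees by treating $u\le D$ and $u>D$ separately. Take $u=|x|/T$, and use $1+|x|\le T(1+u)$ and $\sum_{n\in\Z}\e^{-\pi n^2/(2T^2)}\le1+\sqrt2\,T$.
\end{proof}

\subsection{Reduced bases}

Let $\Lambda$ be a lattice of rank $k\le d$, with a norm $\|\cdot\|$ given by a rational positive definite quadratic form. Put $\theta=2^{-d^2/4}$. The algorithm of \cite{LLL} computes in polynomial time a \emph{reduced basis} $b_1,\dots,b_k$, which satisfies
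\begin{equation}\label{lll}
\theta\prod_{i}\|b_i\|\le\det\Lambda,\qquad \|b_1\|^2\le2^d\|b_i\|^2\quad(1\le i\le k).
\end{equation}
By Hadamard's inequality, each $b_i$ then has distance at least $\theta\|b_i\|$ from the span of the others. Hence, for all real $n_1,\dots,n_k$ and all $i$,
\begin{equation}\label{coord}
\theta\,|n_i|\,\|b_i\|\le\Bigl\|\sum_j n_jb_j\Bigr\|.
\end{equation}

\subsection{Theta series}

Let $\mathfrak H_d$ be the set of complex symmetric $d\times d$ matrices $\tau=X+iY$ with $Y$ positive definite. For $\tau\in\mathfrak H_d$ and $a,b\in\R^d$, define
$$
\Theta(\tau,a,b)=\sum_{y\in\Z^d+a}\E\bigl(\tfrac12\,y^\top\tau y+\la b,y\ra\bigr).
$$
We use the following classical facts \cite[Chapter II]{Mum}. The group $\mathrm{Sp}_{2d}(\Z)$ of integer symplectic matrices $g=\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)$ acts on $\mathfrak H_d$ by $g\tau=(A\tau+B)(C\tau+D)^{-1}$. The matrix $C\tau+D$ is always invertible, and
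\begin{equation}\label{detY}
\det\Im(g\tau)=\frac{\det\Im\tau}{|\det(C\tau+D)|^2}.
\end{equation}

\begin{lemma}\label{rules}
The following identities hold.
\begin{enumerate}[\rm(i)]
\item $\Theta(\tau,a+m,b+m')=\E(\la m',a\ra)\,\Theta(\tau,a,b)$ for $m,m'\in\Z^d$.
\item $\Theta(\tau,a,b)=\Theta(U^\top\tau U,\,U^{-1}a,\,U^\top b)$ for $U\in\mathrm{GL}_d(\Z)$.
\item If $B$ is a symmetric integer matrix with diagonal $\beta\in\Z^d$, then
$$
\Theta(\tau,a,b)=\E\bigl(-\tfrac12a^\top Ba-\tfrac12\la\beta,a\ra\bigr)\,\Theta\bigl(\tau-B,\,a,\,b+Ba+\tfrac12\beta\bigr).
$$
\item Write $a=(a_1,a')$, $b=(b_1,b')$, and
$$
\tau=\begin{pmatrix}t&u^\top\\u&\sigma\end{pmatrix},\qquad
\tau^*=\begin{pmatrix}-1/t&-u^\top/t\\-u/t&\sigma-uu^\top/t\end{pmatrix}.
$$
Then, with the principal square root,
$$
\Theta(\tau,a,b)=(-it)^{-1/2}\,\E(a_1b_1)\,\Theta\bigl(\tau^*,(b_1,a'),(-a_1,b')\bigr).
$$
\end{enumerate}
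In {\rm(ii)--(iv)} the new matrix lies in the orbit of $\tau$ under $\mathrm{Sp}_{2d}(\Z)$. The number $\det\Im\tau$ is unchanged in {\rm(ii)} and {\rm(iii)}, and is divided by $|t|^2$ in {\rm(iv)}.
\end{lemma}

\begin{proof}
Parts (i) and (ii) are substitutions. Part (iii) follows from $n^\top Bn\equiv\la\beta,n\ra\pmod 2$ for $n=y-a\in\Z^d$. For (iv), apply Poisson summation in the first variable:
$$
\sum_{y_1\in\Z+a_1}\E\bigl(\tfrac12ty_1^2+wy_1\bigr)=(-it)^{-1/2}\sum_{k\in\Z}\E\Bigl(-ka_1-\frac{(k+w)^2}{2t}\Bigr),
$$
with $w=b_1+\la u,y'\ra$, and take $k+b_1$ as the new variable. The symplectic matrix in (iv) has $A=D=I-E$ and $B=-C=E$, where $E=\operatorname{diag}(1,0,\dots,0)$. Those in (ii) and (iii) have $C=0$. The last assertion now follows from \eqref{detY}.
\end{proof}

\section{Key ideas of the approximation}\label{s:ideas}

\subsection{Gaussians in place of rational functions}

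For a linear exponent, the sum over a unimodular cone is a product of geometric series. For a quadratic one, even the half-line gives a series $\sum_{n\ge0}q^{n^2}z^n$ that is not rational, so a decomposition into cones does not finish the computation. The sum over the whole line is better behaved, because Lemma~\ref{rules} transforms it into sums of the same kind. We therefore want to express a sum over a polytope through sums over the whole lattice.

\subsection{Sketch of the method for an interval}

The indicator function of $\{0,\dots,N\}$ on $\Z$ is $\frac12\bigl(\sgn(2x+1)+\sgn(2N+1-2x)\bigr)$, and for $t\ne0$ we have
$$
\sgn t=2t\int_{-\infty}^{\infty}\e^{u}\exp\bigl(-\pi\e^{2u}t^2\bigr)\,du.
$$
For $1\le|t|\le 2^{\nu}$, only a range of $u$ of length $O(\nu)$ matters. On this range the trapezoidal rule converges exponentially fast. So polynomially many Gaussians reproduce the jump with exponential accuracy. For a simplex we multiply a bounded number of such expressions. The product is still short, since a product of Gaussians is a Gaussian.

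\subsection{The real exponent}

The factor $\e^f$ can vary over a doubly exponential range, so it cannot be replaced by a polynomial of small degree on all of $\p$. However, only the lattice points with $f\ge M-K$ matter, where $K$ is polynomial in the input size. We will enclose these points in polynomially many polytopes on which $f$ varies by $O(K)$. On each of them $\e^{f-M}$ is close to its Taylor polynomial of order $O(K)$.

\section{Approximation of a polytope by Gaussians}\label{s:gauss}

\subsection{The sign function}

For an integer $k\ge1$, put $\rho=1+1/k$, $\kappa=\log\rho$, and
\begin{equation}\label{sk}
s_k(t)=2\kappa\,t\sum_{|j|\le k^2}\rho^{\,j}\exp\bigl(-\pi\rho^{2j}t^2\bigr).
\end{equation}

\begin{lemma}\label{sign}
For real $t$ with $|t|\ge1$ we have $|s_k(t)|\le2$ and $|s_k(t)-\sgn t|\le4|t|\,2^{-k}$.
\end{lemma}

\begin{proof}
We may assume $t\ge1$. Let $F(u)=2\exp(u-\pi\e^{2u})$, so that
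$$
s_k(t)=\kappa\sum_{|j|\le k^2}F(j\kappa+\log t).
$$
The substitution $v=\pi\e^{2u}$ gives the Fourier transform $\widehat F(\xi)=\pi^{-1/2+\pi i\xi}\,\Gamma(\frac12-\pi i\xi)$. Thus $\widehat F(0)=1$ and
$$
|\widehat F(\xi)|=\cosh(\pi^2\xi)^{-1/2}\le\sqrt2\,\e^{-\pi^2|\xi|/2}.
$$
Since $1/\kappa\ge k$, Poisson summation gives
$$
\Bigl|\kappa\sum_{j\in\Z}F(j\kappa+\log t)-1\Bigr|\le2\sqrt2\sum_{n\ge1}\e^{-\pi^2nk/2}\le2^{-k}.
$$
As $F>0$, this proves $0<s_k(t)\le2$.

It remains to bound the omitted terms. We have $\kappa\le\rho-1$ and $\rho^{k^2}\ge2^k$. From $F(u)\le2\e^u$, the terms with $j<-k^2$ contribute at most $2t\,2^{-k}$. From $F(u)\le\e^{-u}$, the terms with $j>k^2$ contribute at most $2^{-k}$.
\end{proof}

\subsection{Approximation theorem}

\begin{theorem}[Short formula in Gaussians]\label{approx}
For fixed $d$ there is a polynomial-time algorithm for the following problem.

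\noindent Input:
\begin{inputlist}
\item a polytope $\p\subset\R^d$,
\item a polynomial $h\in\Q[x_1,\dots,x_d]$,
\item a number $\nu$ in unary encoding.
\end{inputlist}
Output:
\begin{outputlist}
\item a finite index set $\Gamma$,
\item for each $\gamma\in\Gamma$, a number $\alpha_\gamma\in\Q(i)$, a vector $\xi_\gamma\in\Q^d$, and a rational quadratic polynomial $G_\gamma\ge0$ with positive definite quadratic part,
\end{outputlist}
such that
\begin{equation}\label{l1}
\sum_{x\in\Z^d}\Bigl|\,h(x)[\p](x)-\sum_{\gamma\in\Gamma}\alpha_\gamma\,\e^{-\pi G_\gamma(x)}\,\E(\la\xi_\gamma,x\ra)\Bigr|\le2^{-\nu}.
\end{equation}
\end{theorem}

\begin{proof}
A triangulation partitions $\p$ into polynomially many relatively open simplices. After increasing $\nu$, it suffices to treat one of them, say $\s$.

On $\Z^d$, the set $\s$ is described by $m\le2d$ inequalities $\la v_l,x\ra\ge\beta_l$ with integer data, where an equation counts as two inequalities. The affine function $t_l(x)=2(\la v_l,x\ra-\beta_l)+1$ takes odd values on $\Z^d$, and
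$$
[\s](x)=\prod_{l=1}^m\frac{1+\sgn t_l(x)}2\qquad(x\in\Z^d).
$$
We make four changes to the function $h[\s]$. Each will have $\ell^1$-norm at most $2^{-\nu-2}$.

\emph{Step 1: an envelope.} Multiply by $w(x)=\e^{-\pi|x|^2/T^2}$. The change is at most
$$
\pi T^{-2}\sum_{x\in\s\cap\Z^d}|h(x)|\,|x|^2.
$$
The last sum is moderate, so a moderate power of two $T\ge1$ suffices.

\emph{Step 2: smoothing.} Replace $[\s]$ by $\chi(x)=\prod_l\frac12\bigl(1+s_k(t_l(x))\bigr)$. By Lemma~\ref{sign}, the change is at most
$$
2^{m-k}\sum_{x\in\Z^d}|h(x)|\,w(x)\sum_{l=1}^m|t_l(x)|.
$$
By Lemma~\ref{moments} the sum is moderate, and it does not depend on $k$. So a polynomially bounded $k$ suffices.

Expanding the product with \eqref{sk}, we write $hw\chi$ as a sum of $(2k^2+2)^m$ terms of the form
$$
\kappa^{r}\,H(x)\,\e^{-\pi G(x)}.
$$
Here $0\le r\le m$, and $H$ is a rational polynomial of degree at most $D=\deg h+m$. The polynomial $G$ is the sum of $|x|^2/T^2$ and of $r$ terms $\rho^{2j}t_l(x)^2$. Since $|j|\le k^2$, all these data have polynomial size. Moreover $\e^{-\pi G}\le w$.

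\emph{Step 3: removing the amplitude.} For $\delta>0$ put
$$
\tilde x_j=\frac{\E(\delta x_j)-1}{2\pi i\delta}\qquad(1\le j\le d).
$$
Then $|\tilde x_j|\le|x_j|$ and $|\tilde x_j-x_j|\le\pi\delta x_j^2$. A monomial of degree at most $D$ therefore changes by at most $\pi\delta D(1+|x|)^{D+1}$ when $x$ is replaced by $\tilde x$. Replace every $H(x)$ by $H(\tilde x)$. By Lemma~\ref{moments}, the total change is at most $\delta$ times a moderate number that is independent of $\delta$. So we may take for $1/\delta$ a moderate power of two. Each $H(\tilde x)$ is a linear combination of the characters $\E(\delta\la n,x\ra)$, $n\in\{0,\dots,D\}^d$. Its coefficients are explicit rational polynomials in $1/(2\pi i\delta)$ of degree at most $D$, and they are moderate.

\emph{Step 4: rounding.} We now have an expression of the required form, with polynomially many terms. Each term is bounded by $|\alpha_\gamma|\,w(x)$, and $\sum_xw(x)\le(3T)^d$. So it suffices to round the coefficients to polynomially many bits.
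\end{proof}

\begin{remark}
Because \eqref{l1} is an $\ell^1$-estimate, it survives multiplication by any function of modulus one. The formula can be computed once and then used for every phase.
\end{remark}

\section{Computation of theta sums}\label{s:theta}

We first evaluate theta series. The matrices that arise from Theorem~\ref{approx} can be exponentially close to the boundary of $\mathfrak H_d$, where the series has exponentially many significant terms.

\begin{theorem}\label{theta}
For fixed $d$ there is a polynomial-time algorithm that, given $\tau_0\in\mathfrak H_d$ with entries in $\Q(i)$, vectors $a,b\in\Q^d$, and $\nu$ in unary, computes $\Theta(\tau_0,a,b)$ within $2^{-\nu}$.
\end{theorem}

\begin{proof}
Let $q$ be a common denominator of all real and imaginary parts in the input, and let $Y_0=\Im\tau_0$. Starting from $\tau=\tau_0$, and writing $\tau=X+iY$ for the current matrix, we repeat the following round. The scalar factors given by Lemma~\ref{rules} are recorded.
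\begin{enumerate}
\item By rule (ii), make the standard basis reduced for the form $Y$.
\item By rule (iii), make $|X_{jl}|\le\frac12$ for all $j,l$. By rule (i), move $a$ and $b$ into $[0,1)^d$.
\item If $Y_{11}\ge\frac12$, stop. Otherwise apply rule (iv).
\end{enumerate}

\emph{Number of rounds.} When rule (iv) is applied, $|\tau_{11}|^2\le\frac12$, so $\det Y$ at least doubles. At every stage $\tau=(A\tau_0+B)(C\tau_0+D)^{-1}$ for an integer symplectic matrix. Then $\Delta=q^d\det(C\tau_0+D)$ is a non-zero Gaussian integer, and \eqref{detY} gives
\begin{equation}\label{height}
\det Y_0\le\det Y=\frac{q^{2d}\det Y_0}{|\Delta|^2}\le q^{2d}\det Y_0 .
\end{equation}
Hence rule (iv) is applied at most $2d\log_2q$ times.

\emph{Size of the data.} By Cramer's rule, the entries of $\Delta\tau$ are Gaussian integers. So $X$ and $Y$ have the common denominator $|\Delta|^2$, which is at most $q^{2d}$ by \eqref{height}. In particular $Y_{jj}\ge q^{-2d}$. After step (1), we have $\prod_jY_{jj}\le\theta^{-2}q^{2d}\det Y_0$ by \eqref{lll} and \eqref{height}. Thus the diagonal entries of $Y$ are moderate, and so are the others, as $Y$ is positive definite. The vectors $a$ and $b$ remain in $\frac1{2q}\Z^d$. After step (2) of any round, the size of $(\tau,a,b)$ is therefore bounded by one fixed polynomial in the size of the input. It follows that all rounds take polynomial time.

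\emph{The final sum.} At the end $\Theta(\tau_0,\cdot,\cdot)$ is expressed as $\lambda\,\Theta(\tau,a,b)$, where $\lambda$ is the product of the recorded factors. They have modulus at least one, and
$$
|\lambda|=(\det Y/\det Y_0)^{1/4}\le q^{d/2}.
$$
Since $Y$ is reduced and $Y_{11}\ge\frac12$, inequalities \eqref{lll} and \eqref{coord} give $y^\top Yy\ge c|y|^2$ for a constant $c>0$. So $\Theta(\tau,a,b)=O(1)$, and the terms with $|y|>r$ contribute $O(\e^{-cr^2})$. It suffices to add the terms with $|y|=O(\sqrt{\nu+\log q})$, and there are polynomially many of them.
\end{proof}

{\small
\begin{example}
Let $d=1$ and $\tau_0=\frac25+i\eta$, with $\eta>0$ very small. Up to errors $O(\eta^2)$, the first two inversions and the translations after them give
$$
\tfrac25+i\eta\;\mapsto\;-\tfrac52+\tfrac{25}4i\eta\;\mapsto\;-\tfrac12+\tfrac{25}4i\eta\;\mapsto\;2+25i\eta\;\mapsto\;25i\eta.
$$
A third inversion makes the imaginary part large, and the algorithm stops. The three factors have total modulus about $(\frac25\cdot\frac12\cdot25\eta)^{-1/2}=(5\eta)^{-1/2}$. This agrees with the size of $\sum_n\E(n^2/5)\,\e^{-\pi\eta n^2}$ predicted by the Gauss sum modulo $5$.
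\end{example}}

\begin{theorem}[Theta sums over polytopes]\label{phase}
For fixed $d$ there is a polynomial-time algorithm that, given a polytope $\p\subset\R^d$, rational polynomials $h$ and $\phi$ with $\deg\phi\le2$, and $\nu$ in unary, computes
$$
\sum_{x\in\p\cap\Z^d}h(x)\,\E(\phi(x))
$$
within $2^{-\nu}$.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{approx} with precision $\nu+1$, multiply by $\E(\phi(x))$, and sum over $\Z^d$. We are left with polynomially many sums $\sum_x\e^{-\pi G(x)}\E(\psi(x))$, with moderate coefficients, where $\psi=\phi+\la\xi,\cdot\ra$. Complete the square in $G$ and expand $\psi$ at the same point. With $y=x+a$, this gives
$$
G(x)=y^\top Yy+G_0,\qquad \psi(x)=\tfrac12y^\top Xy+\la b,y\ra+\psi_0,
$$
with rational data and $G_0\ge0$. The sum equals $\e^{-\pi G_0}\,\E(\psi_0)\,\Theta(X+iY,a,b)$, and Theorem~\ref{theta} evaluates it to the required precision.
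\end{proof}

\begin{remark}
For $h=1$ and $\phi=0$, rounding the output gives a proof of Barvinok's counting theorem that uses neither cones nor rational functions. The theorem also covers phases that are quadratic in $n$ and in a fixed number of integer parts. For instance, $\sum_{n=0}^N\E(\alpha n\lfloor\beta n\rfloor)$ with rational $\alpha,\beta$ is a theta sum over a polygon, because $m=\lfloor\beta n\rfloor$ is defined by two linear inequalities.
\end{remark}

\section{Localization of the exponent}\label{s:local}

In this section $f$ is a rational polynomial of degree at most $3$, and $K>0$ is a rational number in binary encoding. A point $y\in\p\cap\Z^d$ is called \emph{high} if $f(y)\ge M-K$, where $M=\max_{\p\cap\Z^d}f$. The algorithms below do not know $M$.

\subsection{Cells}

Write $\p=\{x:\sigma_j(x)\ge0,\ 1\le j\le m\}$, where the $\sigma_j$ are affine functions with integer coefficients and linear parts $\ell_j$. Choose a polynomially bounded $L$ with $\sigma_j<2^L$ on $\p$. Put $J(0)=\{0\}$, and $J(r)=[r,2r-1]$ for $r=1,2,4,\dots,2^{L-1}$. To each choice of $r_1,\dots,r_m$ we associate a \emph{cell} $\c$ and a symmetric polytope $\b$:
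$$
\c=\{x:\sigma_j(x)\in J(r_j)\text{ for all }j\},\qquad
\b=\{z:|\ell_j(z)|\le r_j\text{ for all }j\}.
$$
The cells are disjoint and contain all lattice points of $\p$. From the definitions,
\begin{equation}\label{reflect}
\c-\c\subseteq\b,\qquad \c+\b\subseteq\p .
\end{equation}
Distinct non-empty cells lie in distinct regions of the arrangement of the $mL$ hyperplanes $\sigma_j=2^l-\frac12$, $0\le l<L$. So there are at most $(mL+1)^d$ of them. The same bound holds when only some of the $m$ conditions are imposed. Hence the non-empty cells can be listed in polynomial time, by adding one condition at a time and using linear programming.

\subsection{Cuts}

Put $Q_x(z)=\frac12z^\top\nabla^2f(x)\,z$. This is a quadratic form in $z$ and an affine function of $x$. Since $\deg f\le3$, Taylor's formula gives the identities
\begin{align}
f(y+z)+f(y-z)-2f(y)&=2Q_y(z),\label{second}\\
f(y)-f(x)-\la\nabla f(x),y-x\ra&=\tfrac23Q_x(y-x)+\tfrac13Q_y(y-x).\label{taylor}
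\end{align}

\begin{lemma}\label{cut}
Let $x,x'$ be lattice points of a cell $\c$ with $f(x')>f(x)+2K$. There is a vector $w\in\Z^d$, possibly zero, such that every high point $y\in\c$ satisfies
$$
\la w,y-x\ra\ge1.
$$
Its size is bounded by a fixed polynomial in the size of $\p$ and $f$. If $\deg f\le2$, it can be computed in polynomial time. If $\deg f=3$, the computation needs in addition a maximizer of $Q_x$ on $\b\cap\Z^d$.
\end{lemma}

\begin{proof}
It suffices to find a rational $w$ with $\la w,y-x\ra>0$ and to clear denominators. Let $y\in\c$ be high. For $z\in\b\cap\Z^d$, both points $y\pm z$ lie in $\p\cap\Z^d$ by \eqref{reflect}. So \eqref{second} gives
\begin{equation}\label{concave}
Q_y(z)\le K\qquad\text{for all }z\in\b\cap\Z^d.
\end{equation}

Suppose first that $Q_x\le K$ on $\b\cap\Z^d$. Since $y-x\in\b$, identity \eqref{taylor} gives
$$
f(y)\le f(x)+\la\nabla f(x),y-x\ra+K.
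$$
On the other hand, $f(y)\ge f(x')-K>f(x)+K$. So $w=\nabla f(x)$ works. If $\deg f\le2$, then $Q_x=Q_y$, and \eqref{concave} shows that we are in this case whenever $\c$ contains a high point. If it contains none, any $w$ works.

Otherwise a maximizer $z_0$ satisfies $Q_x(z_0)>K\ge Q_y(z_0)$. The function $y\mapsto Q_x(z_0)-Q_y(z_0)$ is affine and vanishes at $x$, so it equals $\la w,y-x\ra$ for some $w$. It is positive at every high point of $\c$.

In both cases $w$ is determined by $f$ and by lattice points of $\p$ and $\b$, which gives the bound on its size.
\end{proof}

\subsection{Slices and grids}

The next lemma is a form of Lenstra's alternative \cite{Len}. For a finite set $\mathcal G$, put $\osc_{\mathcal G}f=\max_{\mathcal G}f-\min_{\mathcal G}f$.

\begin{lemma}\label{grid}
There is a constant $c_0\ge2$ with the following property. Given a polytope $\q\subset\R^d$ of dimension $k\ge1$ whose affine hull contains a lattice point, one can compute in polynomial time one of the following.
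\begin{enumerate}[\rm(a)]
\item At most $c_0$ disjoint hyperplane sections of $\q$, of dimension less than $k$, which contain $\q\cap\Z^d$.
\item A set $\mathcal G\subseteq\q\cap\Z^d$ of $4^k$ points, affinely spanning the hull of $\q$, such that for every $x\in\mathcal G$:
\begin{enumerate}[\rm(b1)]
\item $|f(y)-f(x)|\le c_0\osc_{\mathcal G}f$ for all $y\in\q$ and all polynomials $f$ of degree at most $3$;
\item for every $w\in\R^d$, the set $\{y\in\q:\la w,y-x\ra\le0\}$ has at least $1/c_0$ of the $k$-dimensional volume of $\q$.
\end{enumerate}
\end{enumerate}
\end{lemma}

\begin{proof}
Choose vertices $v_0,\dots,v_k$ of $\q$ that span a simplex of maximal volume, and let $o$ be its centroid. By maximality, every point of $\q$ has the form $v_0+\sum t_j(v_j-v_0)$ with $|t_j|\le1$. Take the Euclidean norm in which the vectors $(v_j-v_0)/(k(k+1))$ are orthonormal, and let $\mathcal B$ be its unit ball. Then
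$$
o+\mathcal B\subseteq\q\subseteq o+\alpha\mathcal B,\qquad \alpha=2d^2(d+1).
$$
The lattice points of the affine hull of $\q$ form a translate of a lattice of rank $k$. Compute a reduced basis $b_1,\dots,b_k$ of this lattice for the chosen norm, and put $\varepsilon=1/(7d)$.

Suppose that $\|b_j\|>\varepsilon$ for some $j$. By \eqref{coord}, the $j$-th coordinate in this basis varies by at most $2\alpha/(\theta\varepsilon)$ on $\q$. Slicing $\q$ at the integer values of this coordinate gives (a).

Otherwise choose integer multiples $g_j$ of $b_j$ with $\varepsilon/2<\|g_j\|\le\varepsilon$. Rounding the coordinates of $o$ gives a lattice point $x_0$ with $\|x_0-o\|\le k\varepsilon/2$. Put
$$
\mathcal G=\Bigl\{x_0+\sum_jn_jg_j:\ n\in\{0,1,2,3\}^k\Bigr\}\subseteq o+\tfrac12\mathcal B.
$$
By \eqref{coord}, every point of $\q$ equals $x_0+\sum n_jg_j$ with real $|n_j|\le2(\alpha+1)/(\theta\varepsilon)$. Lagrange interpolation of $f-f(x)$ on $\{0,1,2,3\}^k$ now gives (b1). Finally, $x+\frac12\mathcal B\subseteq\q$, and the set in (b2) contains at least half of this ball. So it has at least $\frac12(2\alpha)^{-k}$ of the volume of $\q$.
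\end{proof}

\subsection{Localization theorem}

\begin{theorem}\label{local}
For fixed $d$ there is a polynomial-time algorithm for the following problem, where $c$ is a positive integer depending only on $d$.

\noindent Input:
\begin{inputlist}
\item a polytope $\p\subset\R^d$,
\item a rational polynomial $f$ of degree at most $3$,
\item a rational number $K>0$ in binary encoding.
\end{inputlist}
Output:
\begin{outputlist}
\item pairwise disjoint polytopes $\q_\gamma\subseteq\p$, whose union contains all high points,
\item points $x_\gamma\in\q_\gamma\cap\Z^d$ with $|f(y)-f(x_\gamma)|\le cK$ for all $y\in\q_\gamma$.
\end{outputlist}
In particular, one can find in polynomial time a maximizer of $f$ on $\p\cap\Z^d$, or decide that this set is empty.
\end{theorem}

\begin{proof}
The last assertion follows from the first, for the same degree. Indeed, let $N$ be a common denominator of the coefficients of $f$, and take $K=1/(2cN)$. Then $f$ is constant on the lattice points of each $\q_\gamma$. So the best $x_\gamma$ is a maximizer, and the list is empty exactly when $\p\cap\Z^d$ is.

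We run the argument below first for $\deg f\le2$ and then for $\deg f=3$. In the second run, the result of the first supplies the maximizer needed in Lemma~\ref{cut}. Thus in both runs the cuts can be computed in polynomial time.

For each non-empty cell $\c$, apply the following procedure to $\q=\c$.
\begin{enumerate}
\item If $\q$ is empty or its affine hull has no lattice point, discard it. If $\q$ is a single lattice point, output it. Otherwise apply Lemma~\ref{grid}.
\item In case (a), apply the procedure to each section.
\item In case (b), if $\osc_{\mathcal G}f\le2K$, output $\q$ with any point of $\mathcal G$.
\item In case (b), if $\osc_{\mathcal G}f>2K$, choose $x,x'\in\mathcal G$ with $f(x')>f(x)+2K$. Compute $w$ by Lemma~\ref{cut}, and apply the procedure to $\q\cap\{y:\la w,y-x\ra\ge1\}$.
\end{enumerate}
No high point is ever removed, and the polytopes in the output are disjoint. Property (O$_2$) holds with any $c\ge2c_0$, by (b1).

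To bound the running time, follow one branch of the recursion. Step (2) lowers the dimension, so it occurs at most $d$ times. Consider consecutive occurrences of step (4) in the same dimension $k$. By (b2), each multiplies the Euclidean $k$-volume by at most $1-1/c_0$. The volume is moderate at the start. It is at least $1/k!$ whenever step (4) applies, since $\q$ then contains $k+1$ affinely independent lattice points. Hence step (4) occurs polynomially often on a branch. Each cell gives at most $c_0^d$ branches.

Every polytope that occurs is a cell intersected with polynomially many cuts and at most $d$ hyperplanes from step (2). The size of a cut is bounded in terms of the original input. The size of a hyperplane is polynomial in the size of the polytope that it slices, and this bound is iterated at most $d$ times. So all data have polynomial size.
\end{proof}

{\small
\begin{example}
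No such localization exists in degree four. Let $f=-\beta(x_2-x_1^2)^2$ on $[0,N]\times[0,N^2]$. The maximizers are the points $(n,n^2)$. If $n\ne n'$ have the same parity, the midpoint of the two maximizers is a lattice point at which $f\le-\beta$. For $\beta>2cK$, a polytope satisfying (O$_2$) therefore contains at most two maximizers. More than $N/2$ polytopes are needed, which is exponential in the size of the input.
\end{example}}

\section{Computation of the weighted sums}\label{s:main}

\subsection{The main theorem}

\begin{theorem}\label{main}
For every fixed $d$ there is a deterministic polynomial-time algorithm for the following problem.

\noindent Input:
\begin{inputlist}
\item a rational polytope $\p\subset\R^d$,
\item a rational polynomial $h$ of any degree, in dense representation,
\item a rational polynomial $f$ of degree at most $3$,
\item a rational polynomial $\phi$ of degree at most $2$,
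\item a number $\nu$ in unary encoding.
\end{inputlist}
Output: the statement that $\p\cap\Z^d$ is empty, or else
\begin{outputlist}
\item the number $M=\max\{f(x):x\in\p\cap\Z^d\}$,
\item a number $Z\in\Q(i)$ such that
$$
\Bigl|\,Z-\e^{-M}\sum_{x\in\p\cap\Z^d}h(x)\,\e^{f(x)}\,\e^{2\pi i\phi(x)}\Bigr|\le2^{-\nu}.
$$
\end{outputlist}
\end{theorem}

The factor $\e^{-M}$ is needed because the sum itself can have exponentially many digits.

\begin{proof}
Decide emptiness and compute $M$ by Theorem~\ref{local}. Compute a polynomially bounded integer $A\ge0$ with $\sum_{x\in\p\cap\Z^d}|h(x)|\le2^A$, and put $K=\nu+A+2$. Apply Theorem~\ref{local} with this $K$, and keep only the polytopes with $f(x_\gamma)\ge M-(c+1)K$. By property (O$_2$) of that theorem, they still contain all high points. The lattice points outside them contribute at most $2^A\e^{-K}$ to the normalized sum.

At the lattice points of the remaining polytopes we have
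$$
-(2c+1)K\le f-M\le0.
$$
Let $P(u)=\sum_{j=0}^nu^j/j!$ with $n=6(2c+1)K$. For $-(2c+1)K\le u\le0$,
$$
|\e^u-P(u)|\le\frac{|u|^{n+1}}{(n+1)!}\le\Bigl(\frac{\e}{6}\Bigr)^{n+1}\le2^{-K}.
$$
So replacing $\e^{f-M}$ by $P(f-M)$ changes the sum by at most $2^{A-K}$. The two errors add up to at most $2^{-\nu-1}$.

The polynomial $h\cdot P(f-M)$ has degree at most $\deg h+3n$. Since $d$ is fixed, its dense representation has polynomial size and can be computed in polynomial time. Apply Theorem~\ref{phase} to this amplitude on each remaining polytope, with total error at most $2^{-\nu-1}$, and add the results.
\end{proof}

\subsection{Partition functions and quadratic equations}

For $h=1$ and $\phi=0$ the normalized sum is at least $1$. Theorem~\ref{main} then gives the partition function $\sum\e^{f(x)}$ with \emph{relative} error $2^{-\nu}$. This also yields exact counts.

\begin{corollary}
Fix $d$. Given $\p$, a polynomial $f$ of degree at most $3$ with integer coefficients, and $J$ in unary, one can compute in polynomial time the numbers
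$$
N_j=\#\{x\in\p\cap\Z^d:f(x)=M-j\},\qquad 0\le j\le J.
$$
\end{corollary}

\begin{proof}
Choose a polynomially bounded integer $\beta$ with $\e^{-\beta}\,\#(\p\cap\Z^d)\le\frac14$. Theorem~\ref{main}, applied to $\beta f$, computes $\sum_{j\ge0}N_j\e^{-\beta j}$ within $\frac18\e^{-\beta J}$. The integers $N_0,\dots,N_J$ are read off one after another by rounding.
\end{proof}

\begin{corollary}
Fix $d$ and $r$. Given $\p$, quadratic polynomials $Q_1,\dots,Q_r$ with integer coefficients, and a modulus $q$, the number of $x\in\p\cap\Z^d$ with $Q_1(x)\equiv\dots\equiv Q_r(x)\equiv0\pmod q$ can be computed in time $q^r$ times a polynomial in the size of the input.

In particular, for a fixed polytope $\p$ and a fixed quadratic $Q$, the integer solutions of $Q(x)=0$ in $n\p$ can be counted in time $n^2(\log n)^{O(1)}$.
\end{corollary}

\begin{proof}
The count is the average, over $a\in(\Z/q\Z)^r$, of the theta sums with phase $\sum_ja_jQ_j/q$. Compute each within $\frac14$ and round the average. For the last statement, take $q=O(n^2)$ larger than the maximum of $|Q|$ on $n\p$.
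\end{proof}

\subsection{Dedekind zeta functions}

Let $\mathbb K$ be a number field of degree $d$. The approximate functional equation for $\zeta_{\mathbb K}(\frac12+it)$ has about $t^{d/2}$ terms. The next result extends Hiary's exponent $\frac13$ for $\mathbb K=\Q$ to all fields. It is an algorithmic counterpart of Heath-Brown's bound $\zeta_{\mathbb K}(\frac12+it)=O(t^{d/6+\epsilon})$ \cite{HB}. The cone decomposition in the proof is a variant of Shintani's \cite{Shi}.

\begin{corollary}
Fix $\mathbb K$ and $\lambda>0$. For large rational $t$, given with $O(\log t)$ bits, $\zeta_{\mathbb K}(\frac12+it)$ can be computed within $t^{-\lambda}$ in time $t^{d/3}(\log t)^{O(1)}$.
\end{corollary}

\begin{proof}
Put $s=\frac12+it$ and $X=\lceil t\rceil^{A}$, for a fixed integer $A\ge2(\lambda+d+1)$. Summing over the non-zero ideals, we have
$$
\sum_{\a}(N\a)^{-s}\e^{-N\a/X}=\frac1{2\pi i}\int_{\Re u=2}\zeta_{\mathbb K}(s+u)\,\Gamma(u)\,X^u\,du .
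$$
Move the contour to $\Re u=-\frac12$, using the standard bound $\zeta_{\mathbb K}(iy)=O((2+|y|)^d)$. The pole at $u=1-s$ contributes $O(X^{1/2}\e^{-\pi t/2})$, and the new integral is $O(X^{-1/2}t^d)$. So the sum equals $\zeta_{\mathbb K}(s)+O(t^{-\lambda-1})$.

The ideals in one class are the $x\b^{-1}$, where $\b$ is a fixed ideal and $x$ runs over $\b\setminus\{0\}$ modulo units. Identify $\b$ with $\Z^d$. By Dirichlet's unit theorem, there is a finite union $C$ of closed rational polyhedral cones that meets every orbit and on which the norm vanishes only at $0$. Only finitely many units $u$ satisfy $uC\cap C\ne\{0\}$. Hence the number $m(x)$ of units with $ux\in C$ is constant on the relatively open cones of a rational subdivision of $C\setminus\{0\}$. Giving $x$ the weight $1/m(x)$, we obtain a fixed rational combination of sums
$$
\sum_{x\in\c\cap\Z^d}P(x)^{-s}\,\e^{-P(x)/X}.
$$
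Here $\c$ is a relatively open rational cone, $P=\pm N/N\b$ is a form of degree $d$, and $P(x)\asymp|x|^d$ on $\c$.

The terms with $|x|>X^2$ are negligible. Those with $|x|=O(t^{1/3})$ are added directly. The others lie in $O(\log t)$ shells $R\le|x|_\infty<2R$. Partition each shell into $O(t^{d/3})$ half-open cubes of side $r\asymp Rt^{-1/3}$.

Consider a cube that meets $\c$ in a rational point $x_0$. The function $\log(P/P(x_0))$ is holomorphic and bounded on a complex polydisc of radius $\asymp R$ about $x_0$. On the polydisc of radius $2r$, therefore, $P/P(x_0)=1+O(t^{-1/3})$, and $t\log P$ differs from its Taylor polynomial of degree two by $O(t\,r^3/R^3)=O(1)$. Rounding that polynomial, we can write
$$
P^{-s}\e^{-P/X}=H\cdot\E(\phi),
$$
where $\phi$ is a rational quadratic polynomial and $H$ is holomorphic and $O(1)$ on the smaller polydisc. By Cauchy's estimates, a Taylor polynomial of degree $O(\log t)$ approximates $H$ on the cube within any fixed negative power of $t$. Its coefficients are obtained by power series arithmetic in time $(\log t)^{O(1)}$. There are only $t^{O(1)}$ terms in all, so this accuracy suffices. Theorem~\ref{phase} now evaluates the sum over the intersection of $\c$ with the cube in time $(\log t)^{O(1)}$.
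\end{proof}

\section{Hardness for higher degrees}\label{s:hard}

\begin{theorem}\label{hard}
Let $d=2$, $h=1$ and $\nu=2$, and let $\p$ be a rectangle. Computing the output of Theorem~\ref{main} is $\#$P-hard in each of the following cases:
\begin{enumerate}[\rm(a)]
\item $f=0$ and $\deg\phi=3$;
\item $\phi=0$ and $\deg f=4$.
\end{enumerate}
\end{theorem}

\begin{proof}
We use the counting version of the subset sum problem, which is $\#$P-complete \cite{Sim}. Given positive integers $w_1,\dots,w_n$ and an integer $w_0$ with $|w_0|\le\sum_{j\ge1}w_j$, it asks for the number $N$ of vectors $\epsilon\in\{\pm1\}^n$ with $\sum_j\epsilon_jw_j=w_0$. As in \cite{MA}, we encode the signs by square roots modulo a composite number.

Put $V=4\sum_{j\ge1}w_j$. Let $q_j$ be the least power of the $j$-th odd prime that exceeds $8nV$, and put $b=q_1\cdots q_n$. Choose integers $u_j$ prime to $q_j$ with $|u_j-q_jw_j/V|\le1$, and define
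$$
x_\epsilon=\sum_{j=1}^n\epsilon_j\,u_j\,b/q_j .
$$
Modulo $q_j$, the number $x_\epsilon$ is the unit $\epsilon_ju_jb/q_j$. So all the $x_\epsilon$ have the same square $a\in[0,b)$ modulo $b$, and they represent each of its $2^n$ square roots exactly once. Moreover,
$$
\Bigl|\frac{x_\epsilon}b-\frac1V\sum_j\epsilon_jw_j\Bigr|\le\sum_j\frac1{q_j}<\frac1{8V}.
$$
Let $I$ be the interval defined by $|x/b-w_0/V|\le1/(2V)$. Both $I$ and all the $x_\epsilon$ lie in $(-b/2,b/2)$. Also, $x_\epsilon\in I$ if and only if $\sum_j\epsilon_jw_j=w_0$. Therefore
$$
N=\#\{x\in I\cap\Z:x^2\equiv a\pmod b\}.
$$
All these numbers have polynomial size. Let $\p=I\times[0,b-1]$.

(a) For $\phi(x,y)=y(x^2-a)/b$, summing over $y$ first shows that the sum equals $bN$.

(b) Let $f(x,y)=-(b^2+3)(x^2-a-by)^2$. It has exactly $N$ zeros in $\p\cap\Z^2$. If $M<0$, then $N=0$. If $M=0$, the other lattice points contribute at most $b^2\e^{-b^2-3}<\frac18$, so $N$ is the integer nearest to $Z$.
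\end{proof}

The same instances can be placed in any dimension $d\ge2$. Together with Theorem~\ref{main}, this gives the classification announced in the introduction.

\begin{corollary}
Fix $d\ge2$ and non-negative integers $k_1,k_2$. Consider the evaluation, in the sense of Theorem~\ref{main}, of $S(\p,W)$ for the weights \eqref{weight} with $\deg f\le k_1$ and $\deg\phi\le k_2$. This problem is solvable in polynomial time if $k_1\le3$ and $k_2\le2$, and it is $\#$P-hard otherwise.
\end{corollary}

\end{document}
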